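\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ho}{\hat\omega}
\newcommand{\hO}{\hat\Omega}

\begin{document}

\title[Stable phases]{Every Gapped Ground State of a Quantum Spin System\\ Lies in a Stable Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gapped phase of matter is supposed to survive weak local perturbations. A gapped Hamiltonian need not do so, and the known stability theorems require further structure, such as frustration-freeness together with local gaps and local indistinguishability. We prove that for gapped \emph{states} no further structure is needed. Let $\omega$ be a gapped ground state of a short-range interaction $H$ on $\bZ^\nu$, in any dimension. We construct an arbitrarily weak interaction $S$, with stretched exponential decay and non-negative terms that vanish in $\omega$, with the following property. For every sufficiently weak short-range perturbation $V$, the interaction $H+S+V$ has a ground state that is automorphically equivalent to $\omega$, and the gap does not decrease. The interaction $S$ is independent of $V$, and translation invariance is not assumed. The proof combines the spectral flow with a hierarchy of local error-correcting procedures, which we construct from the gap alone.
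\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two expectations lie behind the notion of a gapped quantum phase. One is that ground states joined by a curve of gapped Hamiltonians have the same long-distance structure. Building on \cite{HW}, Bachmann, Michalakis, Nachtergaele and Sims turned this into a theorem \cite{BMNS}: such states are related by a quasi-local automorphism, the spectral flow. The other is that a phase occupies an open region, so that gapped curves exist in every direction. This is what makes a classification of gapped states a classification of phases of matter. In \cite{BMNS} the persistence of the gap is a hypothesis. It leaves open whether some gapped ground states are inherently fine-tuned, in the sense that no Hamiltonian supports them robustly.

The gap of a given Hamiltonian does not guarantee stability. The state with all spins up is a gapped ground state of the Ising ferromagnet, but in an arbitrarily weak opposing field no ground state is close to it. Stability theorems therefore assume more. They cover perturbations of classical and AKLT-type models \cite{Yar}, free fermions \cite{DS,Has}, and commuting models with topological order \cite{BHM}. The most general ones for lattice spin systems treat frustration-free models with local topological quantum order and lower bounds on the gaps of finite regions \cite{MZ,NSY2}. Checking these conditions is a substantial problem even for particular models; see \cite{JNY}. Under the assumption of a gap alone, Yin and Lucas \cite{YL} proved that a weakly perturbed system has a dressed ground state that lives for a very long time. That state is in general only metastable.

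In the Ising example the fault lies with the Hamiltonian, since a weak field in the right direction makes the same state stable. We prove that this is always the situation. Our main result is Theorem~\ref{thm:main}. For any gapped ground state $\omega$ of any short-range interaction $H$, there is an arbitrarily weak interaction $S$ that does not change $\omega$, and such that
\[
H+S+V
\]
has a gapped ground state automorphically equivalent to $\omega$ for \emph{all} sufficiently weak $V$. We assume nothing about frustration, local gaps, indistinguishability, entanglement or dimension.

The method can be described as follows. An instability comes from a competing state that looks like $\omega$ up to some length scale and has the same energy density. This may happen at arbitrarily large scales. The gap provides, at each scale, a quasi-local test that distinguishes $\omega$ from all competitors, and one would like to add these tests to $H$ with small coefficients. But a large test also rejects the perturbed ground state, which differs from $\omega$ by a positive density of local errors. It then acts as a new perturbation, too strong to be controlled by the tests at larger scales. Our remedy is to \emph{correct the errors before testing}. The terms of $S$ are tests pulled back through a hierarchy of local decoders. The decoders do not depend on $V$. They remove the dressing produced by any weak perturbation, and they do nothing to a state without local excitations, so that they cannot conceal a competitor.

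Several ingredients have known origins. The iteration is of KAM type, as in \cite{BHM}, and the spectral flow is used for local block diagonalization as in \cite{MZ}. Rewriting a gapped Hamiltonian so that its terms annihilate the ground state is due to Kitaev \cite[Appendix D]{Kit}; see also \cite{KS}. The passage from decoupling to local recovery is standard in approximate error correction \cite{FHKK}, and correcting errors scale by scale goes back to the theory of fault tolerance \cite{Gacs,AGP}. What we add is a decoder for an arbitrary gapped state and its use to build a Hamiltonian.

In Section~\ref{sec:setup} we state the theorem and collect quasi-locality estimates. Section~\ref{sec:gap} derives the tests and the perturbative step from the gap. The decoder is constructed in Section~\ref{sec:decoder}. Section~\ref{sec:main} contains the induction over scales and a discussion of what the result says about gapped phases.

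\section{Quasi-local interactions and their flows}\label{sec:setup}

\subsection{The set-up and a statement of the main result}

Let $\cA$ be the algebra of quasi-local observables on $\bZ^\nu$ with a copy of $\bC^q$ at each site, and let $\cA_X$ be the subalgebra supported in $X$. Distances are taken in the maximum norm. We write $B_\ell(x)$ for a ball and $X^{+m}$ for the $m$-neighborhood of $X$. For $r\ge1$ and $0<\theta\le1$, set
\[
\|A\|_{x,r,\theta}=\|A\|+\sup_{\ell\ge0}e^{(\ell/r)^\theta}\dist(A,\cA_{B_\ell(x)}).
\]
An \emph{interaction} is a family $K=(K_x)_{x\in\bZ^\nu}$ of self-adjoint elements for which
\[
\|K\|_{r,\theta}=\sup_x\|K_x\|_{x,r,\theta}
\]
is finite for some $r$ and $\theta$. Finite-range interactions, and the exponentially decaying ones of \cite{BMNS}, have $\theta=1$. Put $[K,A]=\sum_x[K_x,A]$. We write $K\equiv K'$ if $[K,A]=[K',A]$ for all local $A$. Automorphisms act on interactions term by term.

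A bounded, piecewise continuous family of interactions $K(s)$, $0\le s\le1$, generates automorphisms by
\[
\frac{d}{ds}\sigma_s(A)=\sigma_s\big(i[A,K(s)]\big),\qquad\sigma_0=\id;
\]
see \cite{BMNS,NSY1}. We call $\sigma=\sigma_1$ a \emph{flow}. States related by a flow are \emph{automorphically equivalent}.

A state $\omega$ is a \emph{ground state of $H$ with gap $\gamma>0$} if
\begin{equation}\label{eq:gap}
\omega(A^*[H,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big)\quad\text{for all local }A.
\end{equation}
Equivalently, the GNS Hamiltonian is non-negative, its kernel is spanned by the cyclic vector $\Omega$, and it has no spectrum in $(0,\gamma)$. Such a state is pure; see \cite[Proposition 5.3.19]{BR}. The interaction may have other ground states. Inequality \eqref{eq:gap} holds, for example, for every thermodynamic limit of unique finite-volume ground states with gap at least $\gamma$.

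\begin{assumption}\label{ass}
$H=(h_x)$ is an interaction with $\|H\|_{r,\theta_0}<\infty$ for some $r\ge1$ and $\theta_0\in(0,1]$, and $\omega$ is a ground state of $H$ with gap $\gamma$.
\end{assumption}

\begin{thm}\label{thm:main}
Let Assumption~\ref{ass} hold and let $0<\theta<\theta_0$. There is $\zeta>0$ such that, for every $\kappa>0$, one can find an interaction $S$ and a number $\epsilon_0>0$ with the following properties.
\begin{enumerate}
\item $S_x\ge0$ and $\omega(S_x)=0$ for all $x$, and $\|S\|_{1,\zeta}\le\kappa$. If $H$ and $\omega$ are translation invariant, then so is $S$.
\item For every interaction $V$ with $\|V\|_{1,\theta}\le\epsilon_0$, there is a flow $\alpha$ such that $\omega\circ\alpha$ is a ground state of $H+S+V$ with gap $\gamma$.
\item The generator of $\alpha$ satisfies $\sup_s\|K(s)\|_{1,\zeta}\le\kappa$, and this norm tends to zero with $\|V\|_{1,\theta}$.
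\end{enumerate}
\end{thm}

In particular, (2) applies to all sufficiently weak perturbations of a given finite range or a given exponential decay rate.

\subsection{Quasi-locality estimates}

From now on $\theta$ is fixed and omitted from the norms. Constants $C,c>0$ may depend on $\nu,q,\theta,H,\gamma$ and may change from line to line.

In the proof, though not in the theorem, we attach ancillas to the spins. The ancilla at $x$ is a Hilbert space, possibly infinite-dimensional, with a distinguished unit vector called its vacuum. Let $n_x$ be the projection orthogonal to that vector. Let $\bE$ be the expectation in the ancilla vacuum, which maps the enlarged algebra onto $\cA$. Put $\ho=\omega\circ\bE$ and denote its GNS vector by $\hO$. The definitions above apply to the enlarged algebra. Automorphisms act trivially on ancillas that are added later.

An automorphism $F$ is \emph{$R$-local} if
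\[
\|F^{\pm1}(A)\|_{x,R\rho}\le R\|A\|_{x,\rho}\quad\text{for all }A,\ x,\ \rho\ge1.
\]
The product of an $R$-local and an $R'$-local automorphism is $RR'$-local.

\begin{lemma}\label{lem:LR}
Let $\sigma$ be a flow with $\|K(s)\|_r\le a$, and put $R=(2+a+r)^C$ with a suitable $C$.
\begin{enumerate}
\item Each $\sigma_s$ is $R$-local.
\item Let $A$ be supported in a finite set $X$. Let $\sigma'$ be a second such flow whose generator agrees with $K$ at the sites of $X^{+m}$. Then $\dist(\sigma_s(A),\cA_{X^{+m}})$ and $\|\sigma_s(A)-\sigma'_s(A)\|$ are at most $R|X|\,\|A\|e^{-(m/R)^\theta}$. The same holds for the inverses.
\item For any $A$, $\sum_y\|[K_y(s),A]\|\le a(2r\rho)^C\|A\|_{x,\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using the conditional expectations of \cite[Section 4.3]{BMNS}, write $K_x$ as a telescopic sum of terms supported in the balls $B_\ell(x)$. In the norm of \cite[Theorem 4.6]{BMNS} with decay function $(1+t)^{-\nu-1}e^{-(t/2r)^\theta/2}$, the resulting interaction has norm at most $Car^C$. That Lieb--Robinson bound gives
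\[
\|[\sigma_s(A),B]\|\le C|X|\,\|A\|\,\|B\|\exp\big(Car^C-c(m/r)^\theta\big)
\]
for $B$ supported outside $X^{+m}$. We use it for $m\ge R$, and the trivial bound for $m<R$. The first estimate in (2) then follows from \cite[Lemma 3.2]{BMNS}, and the second from Duhamel's formula. For (1), approximate $A$ in $B_{\ell/2}(x)$ and apply (2) with $m=\ell/2$. For (3), approximate $K_y$ and $A$ in disjoint balls around $y$ and $x$.
\end{proof}

We use four elementary rules for flows. A product of flows is a flow, generated by running the generators one after the other. The conjugate $F\sigma F^{-1}$ is generated by $F(K(s))$. If $\sigma$ and $\sigma'$ are generated by $K$ and $K'$, then
\begin{equation}\label{eq:picture}
\sigma=\sigma''\sigma',\qquad\text{where $\sigma''$ is generated by }\sigma'_s\big(K(s)-K'(s)\big).
\end{equation}
Finally, if $K_x(s)\hO=0$ for all $x$ and $s$, then $\ho\circ\sigma=\ho$.

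\subsection{Orders of magnitude}

Most of the paper describes one step of an induction. The step depends on a large integer $r$ and on
\[
\epsilon=\exp(-r^{1/(2p)}),
\]
where the integer $p$ is fixed in Section~\ref{sec:main}. A quantity is called
\begin{itemize}
\item \emph{polynomial} if it is at most $r^C$,
\item \emph{small} if it is at most $r^C\epsilon^c$,
\item \emph{negligible} if it is at most $r^Ce^{-cr}$.
\end{itemize}
The constants do not depend on $r$, $p$, $V$ or any lattice site. We assume that $r$ exceeds a threshold, which may depend on $p$. The letter $\eta$ denotes a negligible positive number. Whenever we choose a polynomial length, the choice depends only on $r$ and on the constants in earlier estimates. It is therefore independent of $V$.

An operator is \emph{tame at $x$} if $\|A\|_{x,\rho}$ is polynomial for some polynomial $\rho$. Tame interactions and flows are defined in the same way. They are called small or negligible if their terms, or the terms of their generators, have small or negligible operator norm. An automorphism is tame if it is $R$-local with polynomial $R$. The inequality
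\begin{equation}\label{eq:interp}
\|A\|_{x,2^{1/\theta}\rho}\le2\big(\|A\|\,\|A\|_{x,\rho}\big)^{1/2}
\end{equation}
shows that a tame operator with small or negligible norm has the same property in $\|\cdot\|_{x,\rho}$, for a polynomial $\rho$.

Lemma~\ref{lem:LR} has three consequences that we use throughout. Tame flows are tame automorphisms. A small or negligible tame flow changes a tame operator by a small or negligible amount. Dropping the terms of a tame generator outside a sufficiently large polynomial ball around $x$ has a negligible effect on an operator tame at $x$.

\section{Local consequences of a spectral gap}\label{sec:gap}

Let $w=w_{\gamma/2}$ and $W=W_{\gamma/2}$ be the weight functions of \cite[Lemmas 2.3 and 2.6]{BMNS}. The function $w$ is even and non-negative, $w(0)>0$, $\int w=1$, and its Fourier transform vanishes outside $(-\gamma/2,\gamma/2)$. The function $W$ is odd, with $W(t)=\int_t^\infty w$ for $t>0$. Both decay like $\exp(-c|t|/\ln^2|t|)$.

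Let $\tau_t$ be the dynamics of $H$, and fix $\theta_1\in(\theta,\theta_0)$. For $A\in\cA_X$ the Lieb--Robinson bound gives
\begin{equation}\label{eq:LRH}
\dist(\tau_t(A),\cA_{X^{+m}})\le C|X|\,\|A\|(e^{C|t|}-1)e^{-cm^{\theta_0}}.
\end{equation}
Following \cite{Kit}, put
\[
\bar h_x=\int w(t)\tau_t(h_x)\,dt-\omega(h_x).
\]
The gap implies $\bar h_x\Omega=0$. The interaction $\bar H=(\bar h_x)$ has $\|\bar H\|_1<\infty$ by \eqref{eq:LRH}. Moreover $\bar H\equiv H$, because $\tau_t$ commutes with its generator.

\subsection{Tests for the ground state}

\begin{lemma}\label{lem:lower}
For a finite set $X$ and a self-adjoint $A\in\cA_X$ there is $A^-\in\cA$ with
\[
A-\omega(A)=A^-+(A^-)^*,\qquad A^-\Omega=0.
\]
It satisfies $\|A^-\|\le C|X|\,\|A\|$ and $\dist(A^-,\cA_{X^{+m}})\le C|X|\,\|A\|e^{-m^{\theta_1}}$.
\end{lemma}

\begin{proof}
Take
\[
A^-=\frac{A-\omega(A)}2+\frac{i}{2\pi w(0)}\int_0^\infty w(t)\,\frac{\tau_t(A)-\tau_{-t}(A)}{t}\,dt.
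\]
The integral converges since $\|[H,A]\|\le C|X|\,\|A\|$, and it is self-adjoint. For $E\ge\gamma$ we have $\int_{\mathbb R}w(t)\,t^{-1}\sin(tE)\,dt=\pi w(0)$, which gives $A^-\Omega=0$. For the last bound, split the integral at a sufficiently small multiple of $m^{\theta_0}$ and use \eqref{eq:LRH} and the decay of $w$.
\end{proof}

The next lemma provides a form of local indistinguishability that holds for every gapped state. The price is a buffer whose width is a power of $\ell$.

\begin{lemma}\label{lem:Pi}
For every $x$ and all large $\ell$ there is $\Pi=\Pi_{x,\ell}\in\cA$ such that $0\le\Pi\le1$, $\Pi\Omega=\Omega$, $\|\Pi\|_{x,\ell^C}\le C$, and
\begin{equation}\label{eq:Pi}
\|A\Pi\|\le\|A\Omega\|+e^{-\ell}\|A\|\quad\text{for all }A\in\cA_{B_\ell(x)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $O_1,\dots,O_N$, with $N=q^{2|B_\ell(x)|}$, be the self-adjoint contractions $e_{jj}$, $e_{jk}+e_{kj}$ and $i(e_{jk}-e_{kj})$ formed from matrix units of $\cA_{B_\ell(x)}$. Every $A$ in this algebra is a combination of them with coefficients bounded by $\|A\|$. Set
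\[
\Pi=\Big(1+\lambda\sum_j(O_j^-)^*O_j^-\Big)^{-1},\qquad\lambda=4N^2e^{4\ell}.
\]
Then $\Pi\Omega=\Omega$ and $\|O_j^-\Pi\|\le\lambda^{-1/2}$. Hence $\|\Pi(A-\omega(A))\Pi\|\le e^{-2\ell}\|A\|$. Applied to $A^*A$, this gives \eqref{eq:Pi}. By the resolvent identity, replacing each $O_j^-$ by an approximation in $B_{\ell+m}(x)$ changes $\Pi$ by at most $\exp(C\ell^\nu-m^{\theta_1})$. This proves the locality bound.
\end{proof}

We write
\[
Q_{x,\ell}=(1-\Pi_{x,\ell})^2.
\]
For polynomial $\ell$, this is a positive contraction that is tame at $x$ and annihilates $\Omega$. It dominates, up to a negligible error, every operator of shorter range that nearly annihilates $\Omega$.

\begin{cor}\label{cor:Q}
Let $A=A^*$ be tame at $x$, with $\|A\hO\|$ negligible. Let $\ell$ be any polynomial length above a polynomial threshold determined by the bounds on $A$, and put
\[
\Pi^\perp=1-\Pi_{x,\ell}\prod_{y\in B_\ell(x)}(1-n_y).
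\]
Then $A-\Pi^\perp A\Pi^\perp$ is negligible, and
\begin{equation}\label{eq:dom}
\pm A\le\|A\|\Big(Q_{x,\ell}+\sum_{y\in B_\ell(x)}n_y\Big)+\eta.
\end{equation}
If $A\in\cA$, the same holds with the operators $n_y$ omitted.
\end{cor}

\begin{proof}
Approximate $A$ with negligible error by $A_0$ supported in $B_\ell(x)$. Apply \eqref{eq:Pi} to $\bE(A_0^*A_0)^{1/2}$. It follows that $A(1-\Pi^\perp)$ is negligible, which proves the first claim. The second follows from $(\Pi^\perp)^2\le Q_{x,\ell}+\sum_yn_y$.
\end{proof}

\begin{cor}\label{cor:neutral}
Let $\sigma$ be a tame flow for which all $\|K_x(s)\hO\|$ are negligible. Then $\ho\circ\sigma=\ho\circ\beta$ for a negligible tame flow $\beta$.
\end{cor}

\begin{proof}
Let $\sigma'$ be generated by the terms $\Pi^\perp K_x(s)\Pi^\perp$ of Corollary~\ref{cor:Q}. They annihilate $\hO$, so $\sigma'$ preserves $\ho$. The flow $\sigma''$ in \eqref{eq:picture} is negligible and tame. Take $\beta=\sigma'^{-1}\sigma''\sigma'$.
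\end{proof}

\subsection{The spectral flow without a gap along the path}

The next proposition applies the spectral flow to a path that need not be gapped. It is enough that the gap survives in regions of polynomial size.

\begin{prop}\label{prop:SW}
Let $G$ be a tame spin interaction for which $\omega$ is a ground state with gap $\gamma$, and let $E$ be a small tame spin interaction. There are a small tame flow $\sigma$ of $\cA$ and a small tame interaction $M$ such that
\[
\sigma(G+E)\equiv G+M,\qquad\|M_x\Omega\|\text{ is negligible}.
\]
\end{prop}

\begin{proof}
Let $\tau^s_t$ be the dynamics of $G+sE$ and put $t_0=r^2$. Let $\sigma_s$ be generated by the small tame interaction
\[
K_x(s)=\int_{-t_0}^{t_0}W(t)\tau^s_t(E_x)\,dt.
\]
Integration by parts gives
\begin{equation}\label{eq:parts}
E_x+i[G+sE,K_x(s)]=\int_{-t_0}^{t_0}w(t)\tau^s_t(E_x)\,dt+W(t_0)\big(\tau^s_{t_0}+\tau^s_{-t_0}\big)(E_x).
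\end{equation}
Denote this operator by $M_x(s)$ and set $M_x=\int_0^1\sigma_s(M_x(s))\,ds$. Then $M$ is small and tame. Differentiating $\sigma_s(G+sE)$ shows that $\sigma(G+E)\equiv G+M$.

Fix $x$ and a ball $B$ around $x$ of sufficiently large polynomial radius. Repeat the construction with $E$ replaced by $E^B=\sum_{y\in B}E_y$. By Lemma~\ref{lem:LR}, this changes $K_y(s)$ negligibly for $y$ in the ball of half the radius. Hence it changes $M_x$ negligibly.

The operator $E^B$ has small norm, so $\|E^B\|\le\gamma/4$. In the GNS representation, $G+sE^B$ therefore has a simple lowest eigenvalue with gap at least $\gamma/2$. Replacing $t_0$ by $\infty$ changes the bounded generator $\sum_{y\in B}K_y(s)$, and also $M_x(s)$, negligibly. The flow is then the spectral flow. By \cite[Proposition 2.4 and Corollary 2.8]{BMNS}, it is implemented by unitaries that map $\Omega$ to a ground vector of $G+sE^B$. That vector is an eigenvector of $\int w(t)\tau^s_t(E_x)\,dt$, by the support property of $\widehat w$.

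Thus $M_x\Omega$ is within a negligible distance of $\bC\Omega$. Subtracting the constant $\omega(M_x)$ from $M_x$ completes the proof.
\end{proof}

\section{A decoder for an arbitrary gapped state}\label{sec:decoder}

Let $P_\Omega=|\Omega\rangle\langle\Omega|\otimes1$ be the projection onto the vectors in which the spins are in their ground state and the ancillas are arbitrary. We construct a flow that returns any vector with few local errors to the range of $P_\Omega$. We then show that it also removes a positive density of weak errors.

\subsection{Errors in a known region}

\begin{lemma}\label{lem:recover}
Let $Y$ be finite and $b\ge1$. Attach two ancillas $\bC^q$ to each site of $Y$, forming copies $Y'$ and $Y''$ of $Y$. There are a unitary $R_Y$ on the spins in $Y^{+b}$ and on $Y'Y''$, and a unitary $\psi_Y$ on $Y'Y''$, such that
\[
\|R_Y\hO-\psi_Y\hO\|\le\exp(C|Y|-b^{\theta}/2)
\]
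and $R_YAR_Y^*$ is the copy of $A$ on $Y'$ for every $A\in\cA_Y$.
\end{lemma}

\begin{proof}
Write the GNS space of $\omega$ as $\cH_{Y^{+b}}\otimes\cH'$. By purity, the observables outside $Y^{+b}$ act irreducibly on $\cH'$. For such an observable $B$ and a self-adjoint $A\in\cA_Y$, Lemma~\ref{lem:lower} gives
\[
|\omega(AB)-\omega(A)\omega(B)|=|\omega([A^-,B])|\le C|Y|\,\|A\|\,\|B\|e^{-b^{\theta}}.
\]
Expanding in matrix units on $Y$, we see that the marginal of $\Omega$ on $\cH_Y\otimes\cH'$ is within $\exp(C|Y|-b^\theta)$ of the product of its two marginals, in trace norm.

Let $\Sigma$ exchange $Y$ and $Y'$. Let $\psi_Y$ prepare on $Y'Y''$ a purification of the marginal of $\Omega$ on $Y$. The marginals of $\Sigma\hO$ and $\psi_Y\hO$ on $Y'$ and $\cH'$ are the two states just compared. By Uhlmann's theorem \cite{Uhl} and the Fuchs--van de Graaf inequality, there is a unitary $U$ on $Y^{+b}$ and $Y''$ such that $\|U\Sigma\hO-\psi_Y\hO\|^2$ is at most their distance in trace norm. Take $R_Y=U\Sigma$.
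\end{proof}

\subsection{Errors at unknown locations}

Suppose that some ancillas are already present, and call them old. The decoder uses new ones. Put
\[
g_x=\bar h_x^2+n_x,
\]
where $n_x$ refers to all ancillas at $x$.

\begin{prop}\label{prop:decoder}
For every polynomial $\rho$ there is a tame flow $\delta$, acting on the spins and on new ancillas, with the following properties.
\begin{enumerate}
\item $\ho\circ\delta=\ho$.
\item For some polynomial $\ell$, $\ \delta(n_x)\le r^C\sum_{y\in B_\ell(x)}g_y+\eta$.
\item If $O$ acts on the spins and old ancillas in a union of at most $r$ balls of radius $\rho$, then
\[
\|(1-P_\Omega)\,\delta^{-1}(O)\hO\|\le e^{-r}\|O\|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $m=\nu r+1$. We use polynomial parameters $t_0,\lambda,L,b$, chosen below in this order, with $L$ a multiple of $m$.

\emph{Detection.} For $a=1,\dots,m$, let $\cP_a$ be the partition of $\bZ^\nu$ into cubes of side $L$ whose lowest corners form the set $a(L/m)(1,\dots,1)+L\bZ^\nu$. At the lowest corner of each $\Lambda\in\cP_a$, place a clock $L^2([-t_0,t_0],\mathrm p)$. Here $\mathrm p$ is the probability measure proportional to $w(t)\,dt$, and the vacuum is the constant function. Let $t_\Lambda$ be multiplication by $t$, and let $f_\Lambda$ be the projection orthogonal to the vacuum. We call $\Lambda$ \emph{flagged} if $f_\Lambda=1$. Round $a$ of the detection is the flow $\delta_a$ with the constant generator
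\[
K_x=t_\Lambda\bar h_x,\qquad x\in\Lambda\in\cP_a.
\]

\emph{Correction.} Give every site two further ancillas $\bC^q$. Link two flagged cubes, from any rounds, if their distance is at most $2b$, and call the connected components clusters. Let $\cY$ be a possible cluster of at most $n=2^\nu rm$ cubes, with union $Y$. Let $\chi_\cY$ be the projection, a function of the nearby flags, onto the event that $\cY$ is a cluster. Write $R_Y=e^{iK_Y}$ with $\|K_Y\|\le\pi$.

The operators $\chi_\cY K_Y$ commute, since distinct clusters have disjoint $b$-neighborhoods. Assign each of them to the first clock site of $\cY$ in lexicographic order. The projections assigned to one site are mutually orthogonal, so these operators form a tame interaction. Let $\delta_{\rm c}$ be its flow and set
\[
\delta=\delta_1\cdots\delta_m\delta_{\rm c}.
\]
This is a tame flow. All terms of its generator annihilate $\hO$, which proves (1).

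To prove (2), keep only the terms of the generator in a sufficiently large polynomial ball around $x$, and let $U$ be the resulting unitary. For a vector $\xi$, the detection term at $y$ has norm at most $t_0\|\bar h_y\xi\|$ on $\xi$. The correction term at $y$ has norm at most $\pi\|n_y\xi\|$ on $\xi$. Therefore
\[
\|\delta(n_x)\xi\|\le\|n_x\xi\|+\|U\xi-\xi\|+\eta\|\xi\|\le r^C\sum_y\big(\|\bar h_y\xi\|+\|n_y\xi\|\big)+\eta\|\xi\|.
\]
Squaring gives (2).

We turn to (3). Let $X=\bigcup_{i\le r}B_\rho(x_i)$. Expand $O$ in the $q^{2|X|}$ matrix units of the spins in $X$. The coefficients act on old ancillas, so they commute with $P_\Omega$ and are fixed by $\delta$. It is thus enough to treat a product $O$ of single-site spin contractions, with error $q^{-2|X|}e^{-r}$. The logarithm of this tolerance is polynomial in size. Below, the sign $\approx$ denotes an error at most $e^{-z}$, where $z$ is a prescribed polynomial. Such errors are incurred at most $r^C2^r$ times, so $z$ can be fixed in advance.

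Choose $t_0$ so that $\int e^{itE}\,d\mathrm p(t)\approx0$ uniformly for $E\ge\gamma$. The operators $t_\Lambda$ commute with each other and with all detection generators. For fixed values of them, a round is a spin flow with $\|K\|_1\le Ct_0$, whatever the value of $L$. By Lemma~\ref{lem:LR}(2) we can therefore choose $\lambda$ so that, within the tolerance, each round has two properties. It enlarges the spin support of the evolving errors by at most $\lambda$. It also introduces a dependence only on the clocks of cubes that meet the enlarged support.

Choose $L\ge m(2\rho+2m\lambda+2)$. For each $i$ and each coordinate direction, at most one partition has a face that cuts $B_{\rho+m\lambda}(x_i)$. Since $m>\nu r$, there is a round $a$ in which each of these balls lies inside a single cube. Factor $O=\prod_\Lambda O_\Lambda$ over the at most $r$ cubes of $\cP_a$ that meet $X$.

The first $a-1$ rounds turn $O_\Lambda$, within the tolerance, into a contraction $O'_\Lambda$. It is a function of the earlier $t$'s whose values are spin operators supported in $\Lambda$. In round $a$, all terms within distance $\lambda$ of its support carry the same time $t_\Lambda$. Hence
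\[
\delta_a^{-1}(O'_\Lambda)\approx\tau_{t_\Lambda}(O'_\Lambda)\approx O''_\Lambda,
\]
where $O''_\Lambda$ is a contraction with spin support in $\Lambda$ that depends only on $t_\Lambda$ and the earlier $t$'s. If $\Lambda$ is not flagged, the gap removes the error:
\begin{equation}\label{eq:noflag}
(1-f_\Lambda)O''_\Lambda\hO\approx\int\tau_t(O'_\Lambda)\hO\,d\mathrm p(t)\approx P_\Omega O'_\Lambda\hO=(\omega\otimes\id)(O'_\Lambda)\,\hO.
\end{equation}
The last operator is a scalar function of the earlier $t$'s.

Now write $O''_\Lambda=f_\Lambda O''_\Lambda+(1-f_\Lambda)O''_\Lambda$ in the product over $\Lambda$. Factors belonging to different cubes commute, so \eqref{eq:noflag} applies to each unflagged factor. The later rounds fix these flags and keep the remaining spin supports inside their cubes. We obtain, within the tolerance,
\[
\delta_m^{-1}\cdots\delta_1^{-1}(O)\,\hO\approx\sum_{I}O_I\hO.
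\]
Here $I$ runs over at most $2^r$ sets of cubes. The contraction $O_I$ has spin support in $\bigcup_{\Lambda\in I}\Lambda$, and all cubes of $I$ are flagged in $O_I\hO$. Moreover, $O_I$ acts only on the clocks of the at most $n$ cubes that meet $X^{+m\lambda}$.

Decompose $O_I\hO$ according to the at most $2^n$ patterns of flags. For each pattern, the correction acts as the product of the unitaries $R_Y$ over the clusters, and the clusters cover the spin support of $O_I$. By Lemma~\ref{lem:recover}, conjugation by this product turns $O_I$ into an operator on the ancillas. The same lemma shows that the product maps $\hO$ to within $n\exp(CnL^\nu-b^\theta/2)$ of the range of $P_\Omega$. A sufficiently large polynomial $b$ makes the sum of these errors as small as required.
\end{proof}

\subsection{A positive density of weak errors}

\begin{prop}\label{prop:weak}
Let $u$ be a small tame flow acting on the spins and old ancillas. Let $\delta$ be the decoder for a sufficiently large polynomial $\rho$, determined by the bounds on $u$. Then
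\[
\ho\circ u\circ\delta=\ho\circ\beta\circ j,
\]
where $j$ is a small tame flow that acts only on ancillas and $\beta$ is a negligible tame flow.
\end{prop}

\begin{proof}
Let $K$ generate $u$. By \eqref{eq:interp}, $\|K(s)\|_{\rho_0}\le a$ with $a$ small and $\rho_0$ polynomial. Take $\rho\ge\rho_0r^{1/\theta}$. We have $\ho u\delta=\ho\tilde u$, where $\tilde u=\delta^{-1}u\delta$ is generated by $\tilde K_x=\delta^{-1}(K_x)$. Put
\[
K^\circ_x=(\omega\otimes\id)(\tilde K_x),\qquad\text{so that}\quad P_\Omega\tilde K_xP_\Omega=K_x^\circ P_\Omega,
\]
and let $j$ be generated by $K^\circ$.

For arbitrary sites and times, which we suppress, consider the vectors
\[
v_k=\tilde K_{x_k}\cdots\tilde K_{x_1}\hO,\qquad v_k^\circ=K^\circ_{x_k}\cdots K^\circ_{x_1}\hO,\qquad k\le r.
\]
Each $K_x$ is within $ae^{-r}$ of the operators supported in $B_\rho(x)$. So Proposition~\ref{prop:decoder}(3) gives $\|(1-P_\Omega)v_k\|\le\eta(2a)^k$. The identity
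\[
v_k-v_k^\circ=(1-P_\Omega)v_k+P_\Omega\tilde K_{x_k}(v_{k-1}-v_{k-1}^\circ)
\]
then gives $\|v_k-v_k^\circ\|\le\eta(2a)^k$. Consequently
\begin{equation}\label{eq:words}
\|(\tilde K_x-K_x^\circ)v_k^\circ\|\le\eta(2a)^{k+1}\qquad(k<r).
\end{equation}

Up to a negligible error, $j_s$ acts on $\tilde K_x-K_x^\circ$ by conjugation with the unitary $U_s$ generated by the terms $K_y^\circ$ in a polynomial ball $B$. Since $a$ is small, $2a|B|\le e^{-1}$. Expand $U_s\hO$ in its Dyson series. The orders below $r$ are estimated by \eqref{eq:words}, and the remaining orders have total norm at most $2e^{-r}$. Hence
\[
\|j_s(\tilde K_x-K_x^\circ)\hO\|\le\eta.
\]
By \eqref{eq:picture}, these operators generate $\tilde uj^{-1}$. Corollary~\ref{cor:neutral} gives $\ho\tilde uj^{-1}=\ho\beta$.
\end{proof}

\section{The stabilizing interaction and gapped quantum phases}\label{sec:main}

\subsection{The inductive step}

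For a large integer $r_0$, set
\[
r_{k+1}=r_k^p,\qquad\epsilon_k=\exp\big(-r_k^{1/(2p)}\big),\qquad\mu_k=\exp\big(-r_k^{1/(4p^2)}\big).
\]
Stage $k$ of the construction consists of four objects, none of which depends on $V$:
\begin{itemize}
\item a system of ancillas;
\item an $r_k$-local automorphism $\Delta$ with $\ho\Delta=\ho$, which is the product of the decoders built so far;
\item an interaction $Q=(Q_{x,\ell_k})_x$ with $\|Q\|_{r_k}\le r_k$;
\item a spin interaction $S^k$.
\end{itemize}
Write $r,\epsilon,\mu$ for $r_k,\epsilon_k,\mu_k$. We say that $V$ is \emph{controlled at stage $k$} if there is an $r$-local automorphism $\alpha$ of $\cA$ with the following properties.
\begin{enumerate}
\item[(a)] There are spin interactions $P$ and $E$, with $P_x\ge0$, $P_x\Omega=0$, $\|P\|_r\le r$ and $\|E\|_r\le\epsilon$, such that
\[
\alpha(H+S^k+V)\equiv\bar H+\mu Q+P+E.
\]
\item[(b)] $\alpha\Delta=F\beta j$. Here $F$ and $j$ are $r$-local, $\ho F=\ho$, $j$ acts only on ancillas, and $\beta$ is a flow whose generator is bounded by $\epsilon$ in $\|\cdot\|_r$.
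\item[(c)] $\bE F(g_x)\le rQ_x+\epsilon$ for all $x$.
\end{enumerate}
By (a), $\omega\circ\alpha$ is an approximate gapped ground state, and its competitors up to the scale $\ell_k$ are penalized. By (b), the decoders undo the dressing $\alpha$, up to a weak flow and a change of the ancilla state. By (c), the excitations seen after decoding are already paid for by $Q$.

We use primes for stage $k+1$. In terms of $r$,
\[
\epsilon'=\exp(-r^{1/2}),\qquad\mu'=\exp(-r^{1/(4p)}).
\]
For large $r$ this gives
\begin{equation}\label{eq:orders}
\text{negligible}\le\epsilon'/2,\qquad\text{small}\le\mu'/2,\qquad r^C\mu'\le\mu.
\end{equation}

\begin{prop}\label{prop:step}
Let $p$, and then $r_0$, be sufficiently large. Given stage $k$, there is a stage $k+1$ with
\[
S^{k+1}=S^k+2\mu'T,\qquad T_x\ge0,\quad\omega(T_x)=0,\quad\|T\|_{r'}\le r',
\]
such that every $V$ controlled at stage $k$ is controlled at stage $k+1$. Moreover, $\|E'\|_{r'}\le\epsilon'/2$ and $\alpha'=\sigma\alpha$, where $\sigma$ is a flow whose generator is bounded by $\mu'$ in $\|\cdot\|_{r'}$.
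\end{prop}

\begin{proof}
\emph{Step 1: improving the state.} The terms added to $\bar H$ in $G=\bar H+\mu Q+P$ are positive and annihilate $\Omega$. So $\omega$ is a ground state of $G$ with gap $\gamma$. Take $\sigma$ and $M$ from Proposition~\ref{prop:SW}, and put $\alpha'=\sigma\alpha$. Then
\begin{equation}\label{eq:step1}
\alpha'(H+S^k+V)\equiv\bar H+\mu Q+P+M.
\end{equation}

\emph{Step 2: decoding.} The flow $u=F^{-1}\sigma F\beta$ is small and tame, with bounds independent of $V$. Choose the decoder $\delta$ accordingly and set $\Delta'=\Delta\delta$. Proposition~\ref{prop:weak} gives $\ho u\delta=\ho\beta'j_1$, with $\beta'$ negligible and $j_1$ a small flow on the ancillas. Define
\[
F'=\sigma F\beta\,\delta\,j_1^{-1}\beta'^{-1},\qquad j'=j_1j.
\]
Since $\ho\sigma F\beta=\ho u$, the tame automorphism $F'$ preserves $\ho$. Since $j$ commutes with $\delta$, we have $\alpha'\Delta'=F'\beta'j'$. This will give (b).

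\emph{Step 3: controlling the ancillas.} Let $N_x=\bE F'(n_x)$, where $n_x$ now includes the new ancillas. This is a positive tame spin operator with $N_x\Omega=0$. The flows $\sigma,\beta,j_1,\beta'$ are small, so $F'(n_x)-F\delta(n_x)$ is small.

Apply $\bE F$ to Proposition~\ref{prop:decoder}(2) and use (c). The new ancillas contribute nothing, because $F$ acts trivially on them and $\bE$ puts them in the vacuum. We find
\begin{equation}\label{eq:crude}
N_x\le A_x+a,\qquad A_x=r^C\sum_{y\in B_\ell(x)}Q_y,
\end{equation}
with $\ell$ polynomial and $a$ small. Enlarge $a$ so that also $\|M_x\|\le a$.

Choose a polynomial $\ell'=\ell_{k+1}$ so large that Corollary~\ref{cor:Q} applies to $N_x$, $A_x$, $M_x$ and $\bE F'(g_x)$. Put $Q'_x=Q_{x,\ell'}$. Then
\begin{equation}\label{eq:Mdom}
\bE F'(g_x)\le CQ'_x+\eta,\qquad M_x\ge-aQ'_x-\eta.
\end{equation}
The first inequality will give (c).

The additive error $a$ in \eqref{eq:crude} is too large for the next stage, but it can be made relative. Multiply \eqref{eq:crude} on both sides by $1-\Pi_{x,\ell'}$. By Corollary~\ref{cor:Q}, this changes $N_x$ and $A_x$ negligibly. Hence
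\begin{equation}\label{eq:fine}
N_x\le A_x+aQ'_x+\eta.
\end{equation}

\emph{Step 4: the new test.} The operator $F'^{-1}(Q'_x)$ is a tame positive contraction that annihilates $\hO$. By \eqref{eq:dom}, there is a polynomial $\ell''$ such that
\begin{equation}\label{eq:pullback}
F'^{-1}(Q'_x)\le Q_{x,\ell''}+\sum_{y\in B_{\ell''}(x)}n_y+\eta.
\end{equation}
Define
\[
T_x=\bE\Delta'(Q_{x,\ell''}),\qquad\tilde T_x=\bE F'(Q_{x,\ell''}).
\]
Both are positive, tame, and annihilate $\Omega$. The operator $T_x$ is independent of $V$. Since $j'$ fixes spin operators and $\beta'$ is negligible,
\begin{equation}\label{eq:complete}
\alpha'(T_x)=\bE F'\beta'(Q_{x,\ell''})=\tilde T_x+\text{a negligible tame operator}.
\end{equation}
Thus the improved state passes the new test with negligible error.

Now apply $\bE F'$ to \eqref{eq:pullback} and insert \eqref{eq:fine}. The result is
\[
Y_x:=\tilde T_x+\sum_{y\in B_{\ell''}(x)}(A_y+aQ'_y)-Q'_x\ge-\eta.
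\]
Also $Y_x\Omega=0$. Regrouping the sums gives
\[
Y\equiv\tilde T+mQ-(1-a')Q',
\]
where the number $m$ is polynomial and $a'=a|B_{\ell''}(x)|$ is small.

\emph{Step 5: the new decomposition.} Put
\[
Z_x=2\mu'Y_x+M_x+(1-2a')\mu'Q'_x.
\]
By \eqref{eq:orders} and \eqref{eq:Mdom}, $Z_x\ge-\eta$. Moreover $\|Z_x\Omega\|$ is negligible, and
\[
Z\equiv2\mu'\tilde T+2\mu'mQ+M-\mu'Q'.
\]
Apply Corollary~\ref{cor:Q} once more, with a larger polynomial length. The tame operator $Z'_x=\Pi^\perp(Z_x+\eta)\Pi^\perp$ is positive, annihilates $\Omega$, and differs negligibly from $Z_x$. Combining this with \eqref{eq:step1} and \eqref{eq:complete}, we get
\[
\alpha'(H+S^{k+1}+V)\equiv\bar H+\mu'Q'+\big[P+(\mu-2\mu'm)Q+Z'\big]+E',
\]
with $E'$ negligible and tame. Call the bracket $P'$. By \eqref{eq:orders} its terms are positive, and they annihilate $\Omega$.

All polynomial bounds in these five steps have exponents independent of $k$ and $p$. Fix $p$ larger than all of them. With \eqref{eq:interp} and \eqref{eq:orders}, this gives (a), (b), (c) at stage $k+1$, and the stated bounds on $T$, $E'$ and $\sigma$.
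\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

\emph{The initial stage.} At stage $0$ there are no ancillas and $\Delta=\id$. Take $\ell_0=\lfloor r_0^c\rfloor$, with $c$ so small that Lemma~\ref{lem:Pi} gives $\|Q\|_{r_0}\le r_0$. Put $S^0=\mu_0Q$.

Any $V$ with $\|V\|_1\le\epsilon_0$ is controlled at this stage. Indeed, take all automorphisms equal to the identity, $P=0$ and $E=V$. For (c), the proof of Corollary~\ref{cor:Q} gives $\bar h_x^2\le CQ_x+Ce^{-\ell_0^\theta}$. This suffices if $p$ was taken larger than $1/(c\theta)$. By Proposition~\ref{prop:step}, $V$ is then controlled at every stage. Denote the corresponding automorphisms by $\alpha_k=\sigma^{(k-1)}\cdots\sigma^{(0)}$.

\emph{Convergence.} Let $\zeta=\min\{\theta/2,\,1/(10p^2)\}$. Distinguishing $\ell\le r^2$ and $\ell>r^2$, we have $\ell^\zeta-(\ell/r)^\theta\le r^{2\zeta}$. Hence
\[
\|K\|_{1,\zeta}\le e^{r^{2\zeta}}\|K\|_{r,\theta}.
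\]
For $r_0$ large,
\[
\sum_{k\ge0}2^{k+1}r_k\,\mu_k\,e^{r_k^{2\zeta}}\le\kappa.
\]
Therefore $S=\lim_kS^k$ exists in $\|\cdot\|_{1,\zeta}$, has norm at most $\kappa$, and has non-negative terms that vanish in $\omega$.

Run the generator of $\sigma^{(k)}$, multiplied by $2^{k+1}$, during the time interval $[2^{-k-1},2^{-k}]$. The resulting generator is bounded by $\kappa$ in $\|\cdot\|_{1,\zeta}$. Its flow $\alpha$ is the pointwise norm limit of the $\alpha_k$.

\emph{The gap.} Let $A$ be local and put $B=\alpha_k(A)$. Inequality \eqref{eq:gap} extends to $B$ by approximation, and it holds for the interaction $\bar H+\mu_kQ+P$. By (a) and Lemma~\ref{lem:LR}(3), the state $\omega_k=\omega\circ\alpha_k$ satisfies
\[
\mathrm{Re}\,\omega_k\big(A^*[H+S^k+V,A]\big)\ge\gamma\big(\omega_k(A^*A)-|\omega_k(A)|^2\big)-C_Ar_k^C\epsilon_k,
\]
where $C_A$ depends only on $A$. The imaginary part is bounded in absolute value by $C_Ar_k^C\epsilon_k$. As $k\to\infty$, the commutator converges in norm and the error vanishes. This is \eqref{eq:gap} for $\omega\circ\alpha$ and $H+S+V$.

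\emph{Continuity at $V=0$.} For $V=0$ the induction can be run with $\alpha=\beta=j=\id$ and with $E_x\Omega=0$ throughout. To see this, take $\sigma=\id$ and $M=E$ in Step 1, and $\beta'=j_1=\id$ in Step 2. Then $\tilde T=T$ and $Z_x\Omega=0$, so that $E'_x\Omega=0$. At stage $k$ this gives $\|E\|_{r_k}\le\epsilon_k/2$.

Thus any $V$ with $\|V\|_1\le\epsilon_k/2$ is controlled at stage $k$ with $\alpha=\id$, and the induction may be started there. The norm of the generator is then bounded by a tail of the series above. This proves (3).

\emph{Translation invariance.} Suppose that $H$ and $\omega$ are translation invariant. Then $\bar h_x$, $\Pi_{x,\ell}$ and $R_Y$ can be chosen covariantly, and each $\Delta$ is periodic. Every translate of $\Delta$ is again a product of decoders for $\omega$. Carry (b) and (c) for all these translates at once, with the same $\alpha$. In Step 4, replace $T_x$, $\tilde T_x$ and $Y_x$ by their averages over the finitely many translates of $\Delta'$. All bounds are uniform over the translates, and the relations used in Step 5 are preserved by averaging. The resulting $S$ is translation invariant. \qed

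\subsection{Stability of gapped ground state phases}

Along the segment $H+sS$, $0\le s\le1$, the state $\omega$ remains a ground state with gap $\gamma$. Around the endpoint there is a ball of perturbations, each of which has a gapped ground state automorphically equivalent to $\omega$. In this sense the equivalence class of every gapped ground state, as defined in \cite{BMNS}, is a stable phase. Restricting the classification problem to states that can be realized robustly would therefore exclude nothing.

The theorem applies to frustrated systems, such as the limiting states of the spin-one Heisenberg chains shown to be gapped in \cite{OAI}. It applies to frustration-free models for which local gaps or local indistinguishability are unknown or false. It also covers chiral and fractonic states in any dimension, as soon as they are known to be gapped, and each of several coexisting gapped ground states. In the last case $S$ selects the state in question, as the field does in the Ising model.

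Three limitations should be kept in mind. The theorem does not assert that $H$ itself is stable, which is false in general. It concerns the bulk gap, and makes no claim about boundary spectra or about other ground states of $H+S+V$. Finally, $S$ decays more slowly than the perturbations against which it protects, because it has to exclude competitors at all length scales. We do not know whether $S$ can be chosen of finite range when $H$ has finite range and both $H$ and $\omega$ are translation invariant.

\begin{thebibliography}{99}

\bibitem{AGP} P.~Aliferis, D.~Gottesman, and J.~Preskill, \emph{Quantum accuracy threshold for concatenated distance-3 codes}, Quantum Inf. Comput. \textbf{6} (2006), 97--165.

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, and R.~Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Commun. Math. Phys. \textbf{309} (2012), 835--871.

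\bibitem{BR} O.~Bratteli and D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{BHM} S.~Bravyi, M.~B. Hastings, and S.~Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. \textbf{51} (2010), 093512.

\bibitem{DS} W.~De~Roeck and M.~Salmhofer, \emph{Persistence of exponential decay and spectral gaps for interacting fermions}, Commun. Math. Phys. \textbf{365} (2019), 773--796.

\bibitem{FHKK} S.~T. Flammia, J.~Haah, M.~J. Kastoryano, and I.~H. Kim, \emph{Limits on the storage of quantum information in a volume of space}, Quantum \textbf{1} (2017), 4.

\bibitem{Gacs} P.~G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci. \textbf{32} (1986), 15--78.

\bibitem{Has} M.~B. Hastings, \emph{The stability of free Fermi Hamiltonians}, J. Math. Phys. \textbf{60} (2019), 042201.

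\bibitem{HW} M.~B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B \textbf{72} (2005), 045141.

\bibitem{JNY} T.~Jackson, B.~Nachtergaele, and A.~Young, \emph{Local topological quantum order and spectral gap stability for the AKLT models on the hexagonal and Lieb lattices}, arXiv:2605.12184.

\bibitem{KS} A.~Kapustin and N.~Sopenko, \emph{Local Noether theorem for quantum lattice systems and topological invariants of gapped states}, J. Math. Phys. \textbf{63} (2022), 091903.

\bibitem{Kit} A.~Kitaev, \emph{Anyons in an exactly solved model and beyond}, Ann. Phys. \textbf{321} (2006), 2--111.

\bibitem{MZ} S.~Michalakis and J.~P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun. Math. Phys. \textbf{322} (2013), 277--302.

\bibitem{NSY1} B.~Nachtergaele, R.~Sims, and A.~Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. \textbf{60} (2019), 061101.

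\bibitem{NSY2} B.~Nachtergaele, R.~Sims, and A.~Young, \emph{Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems}, Lett. Math. Phys. \textbf{114} (2024), 24.

\bibitem{OAI} OpenAI, \emph{A boundary-field gap for the spin-one Heisenberg chain}, preprint (2026), github.com/openai/math.

\bibitem{Uhl} A.~Uhlmann, \emph{The ``transition probability'' in the state space of a $*$-algebra}, Rep. Math. Phys. \textbf{9} (1976), 273--279.

\bibitem{Yar} D.~A. Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of classical lattice systems}, Commun. Math. Phys. \textbf{261} (2006), 799--819.

\bibitem{YL} C.~Yin and A.~Lucas, \emph{Prethermalization and the local robustness of gapped systems}, Phys. Rev. Lett. \textbf{131} (2023), 050402.

\end{thebibliography}

\end{document}
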